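\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\LL}{\mathbb L}
\newcommand{\FF}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Annular clasps and canonical bases for skein algebras}
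\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every simple Lie algebra, we prove that the skein module of a closed surface of genus at least two, or of any surface with boundary, is free over $\Z[q^{\pm1}]$. It has a canonical basis, unique up to signs, on which the mapping class group acts by signed permutations. The main tool is a triple clasp formula in the annulus.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{History of Web Bases}

The Kauffman bracket skein module of a surface has a basis of multicurves \cite{Prz}. This basis is defined over Laurent polynomials, involves no choices, and is permuted by the mapping class group. The same holds for the bands basis, in which parallel curves are replaced by a Jones--Wenzl projector \cite{Thu}. Much of the skein theory of $\mathfrak{sl}_2$ rests on these facts.

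For Lie algebras of rank two, Kuperberg replaced curves by webs and Jones--Wenzl projectors by clasps, and he showed that non-elliptic webs give bases in the disc \cite{Kup}. Sikora and Westbury extended these bases to all surfaces \cite{SW}. Their proof uses a confluent set of reduction rules, which is not available in general. Web categories are known in several infinite families \cite{CKM,BERT,BER}, but a presentation does not by itself give a basis.

Clasps offer another approach. Bodish and Wu gave triple clasp formulas for $G_2$, partly with a view to skein theory \cite{BW}. They also asked how clasped webs and their trihedron pairings relate to the dual canonical basis. On a surface with boundary, one obtains a basis over $\Q(q)$ by placing clasps on the edges of a spine and dual canonical invariants at its vertices. This basis depends on the spine and has denominators. On a closed surface its elements are not even linearly independent.

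We overcome these difficulties for every simple Lie algebra $\g$. Let $\cA=\Z[q^{\pm1}]$. For an oriented surface $\Sigma$, let $\Sk(\Sigma)$ be the $\cA$-module of webs on $\Sigma$, labelled by tilting modules of the quantum group, modulo local relations (Definition \ref{def-skein}). After adjoining the root of $q$ needed for the braiding, it is the skein algebra of $\Sigma\times[0,1]$. It has a bar involution with $\bar q=q^{-1}$.

\begin{thm}\label{main}
Let $\Sigma$ be a compact connected oriented surface which either has non-empty boundary or has genus at least two. There is a symmetric bilinear form $\Sk(\Sigma)\times\Sk(\Sigma)\to\Z((q))$, invariant under the mapping class group, with the following properties.
\begin{enumerate}
\item $\Sk(\Sigma)$ has an $\cA$-basis $\mathbb B$ of bar invariant elements with $\ip{x}{y}\in\delta_{xy}+q\Z[[q]]$ for $x,y\in\mathbb B$.
\item This basis is unique up to signs:
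\[
\mathbb B\sqcup-\mathbb B=\{x\in\Sk(\Sigma)\ :\ \bar x=x,\ \ip xx\in1+q\Z[[q]]\}.
\]
In particular, the mapping class group acts on it by signed permutations.
\item Suppose $\Sigma$ is closed, $\gamma$ is a non-separating simple closed curve, and $\la$ is a dominant weight. The webs which meet $\gamma$ in one strand, all of whose weights are $\le\la$, span the same submodule as a subset of $\mathbb B$.
\end{enumerate}
\end{thm}

\subsection{Connection to the Duality Conjectures}

Let $G$ be the simply connected complex group with Lie algebra $\g$. At $q=1$ the skein algebra becomes the ring of functions on the character variety; see \cite{BBJ,Coo}. Specializing Theorem \ref{main} therefore gives the following.

\begin{cor}
For $\Sigma$ as above, the ring $\mathbb C[\Hom(\pi_1\Sigma,G)]^G$ has a basis, canonical up to signs, on which the mapping class group acts by signed permutations.
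\end{cor}

Canonical bases of such rings were conjectured by Fock and Goncharov \cite{FG}. For surfaces with punctures or marked boundary, bases have been constructed using the geometric Satake equivalence \cite{GS1} and cluster theory \cite{GHKK,GS2,DM}. Those methods begin with an ideal triangulation, so they do not apply to closed surfaces. To our knowledge, invariant bases for closed surfaces of genus at least two were previously known only in rank at most two.

\begin{rmk}
We do not fix the signs in Theorem \ref{main}, and we do not address positivity of the structure constants. The closed torus is excluded because our form diverges there (Example \ref{ex-empty}). In a disc our basis is the dual canonical basis, so already for $\mathfrak{sl}_3$ it differs from the non-elliptic basis \cite{KK}.
\end{rmk}

\subsection{Annular Clasps}

An ordinary clasp allows one to cut a web along an arc. To treat closed surfaces we need to cut along a circle. We construct an \emph{annular clasp} $e_\la$ for each dominant weight $\la$: an idempotent in a $q$-adic completion of the category of annular webs, which kills everything factoring through a lower weight. It is given by a triple clasp formula (Theorem \ref{clasp}). The local intersection forms in this formula have entries in a ring which, at $q=0$, is the character ring of a Levi subgroup.

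Several ideas come from earlier work. The characterization in Theorem \ref{main}(2) is that of Kashiwara and Lusztig \cite{Kas}, \cite[\S14.2]{Lus}. The shape of the clasp formula follows \cite{El,BW}. Our form is modelled on the Yang--Mills measure for $\mathfrak{sl}_2$ \cite{BFK} and on the gluing formulas in \cite{Wal}. The annular clasps have predecessors in the cell theory of affine Temperley--Lieb algebras \cite{GL} and in the extremal weight projectors of \cite{QW}. In physics, line defects are expected to give a distinguished basis of the skein algebra \cite{GMN}, and the Schur index gives a form on it \cite{GT}.

\subsection{Structure of the Paper}

Section \ref{sec-webs} defines the skein module and proves Theorem \ref{main} for surfaces with boundary. Section \ref{sec-ann} constructs the annular clasps. Section \ref{sec-closed} defines the form on a closed surface and completes the proof.

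\section{Webs on Surfaces}\label{sec-webs}

\subsection{Almost Orthonormal Bases}

Put $\LL=\Z((q))$ and $\FF=\Q((q))$. Give $\FF$ its $q$-adic absolute value, and order it so that $q$ is a positive infinitesimal. A positive definite form on an $\FF$-vector space defines an ultrametric norm $|x|=|\ip xx|^{1/2}$. We write $x\equiv y$ when $|x-y|<1$.

A family $(s_t)$ is \textbf{almost orthonormal} if $\ip{s_t}{s_u}\in\delta_{tu}+q\Z[[q]]$. In this case $|\sum c_ts_t|=\max|c_t|$, and the completed span consists of the sums with $c_t\to0$. Its \textbf{reduction} is the group of such sums with all $c_t\in\Z[[q]]$, taken modulo $q$. This is a free abelian group with an orthonormal basis. Its \textbf{crystal} is the set of $z$ in the reduction with $\ip zz=1$, namely the classes of the $\pm s_t$. By successive approximation, any lift of a basis of the reduction is again a topological basis, over both $\LL$ and $\FF$.

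The following is a version of Lusztig's lemma.

\begin{lemma}\label{triangular}
Let $S$ be an $\cA$-module with a bar involution, spanned by elements $w_t$. Suppose each index $t$ has a level, lying in a poset where every element has finitely many predecessors. Suppose $S$ maps $\cA$-linearly to the completed span of an almost orthonormal family $(s_t)$, and give $S$ the induced form. Assume that:
\begin{enumerate}
\item[(i)] $w_t$ maps to $s_t$ plus a convergent $\LL$-combination of the $s_u$ of lower level;
\item[(ii)] in $S\ot\Q(q)$, the element $\bar w_t-w_t$ is a combination of the $w_u$ of lower level.
\end{enumerate}
Then $(w_t)$ is a basis of $S$. There is a bar invariant, almost orthonormal basis $(G_t)$, unitriangular with respect to $(w_t)$, with $G_t\equiv s_t$. The $\pm G_t$ are the only bar invariant $x\in S$ with $\ip xx\in1+q\Z[[q]]$.
\end{lemma}

\begin{proof}
Condition (i) gives linear independence, so the coefficients in (ii) lie in $\cA$. Suppose the $G_u$ of level lower than $t$ have been constructed. Then $\bar w_t-w_t=\sum a_uG_u$ with $\bar a_u=-a_u$. Write $a_u=p_u-\bar p_u$ with $p_u\in q\Z[q]$. The element $w=w_t+\sum p_uG_u$ is bar invariant.

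By (i), $w$ maps to $s_t+\sum c_uG_u$ with $c_u\in\LL$ and $c_u\to0$. Let $c'_u\in\cA$ be bar invariant with $c_u-c'_u\in q\Z[[q]]$. Almost all $c'_u$ vanish, and we set $G_t=w-\sum c'_uG_u$.

Finally, if $x=\sum x_tG_t$ has $\ip xx\in1+q\Z[[q]]$, then all $x_t$ lie in $\Z[q]$. If also $\bar x=x$, the $x_t$ are integers whose squares sum to one.
\end{proof}

\subsection{Results of Kashiwara and Lusztig}

Let $P^+$ be the set of dominant weights and $\rho$ the sum of the fundamental weights. Short roots have square length $2$. We write $\mu\le\la$ if $\la-\mu$ is a sum of positive roots, and $\la^*=-w_0\la$.

We use type $1$ modules for $U_q(\g)$, with the coproduct of \cite{Kas}. Let $V_\la$ be the simple module of highest weight $\la$, with a fixed highest weight vector. Let $\Delta_\la\subset\nabla_\la\subset V_\la$ be the Weyl and dual Weyl lattices for the divided power form over $\cA$. We use the spherical structure in which $V_\la$ has dimension $d_\la=\sum_\mu\dim(V_\la)_\mu\,q^{(2\rho,\mu)}$. Put $\delta_\la=q^{(2\rho,\la)}$, so that $\delta_\la d_\la\in1+q\Z[q]$. Let $\cT$ be the category of \textbf{tilting modules} over $\cA$: those having both a finite $\Delta$-filtration and a finite $\nabla$-filtration.

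We will use the following facts.

\begin{enumerate}
\item[(F1)] \cite[\S\S2.5, 5.1]{Kas}, \cite[\S19.3]{Lus}. Each $V_\la$ has a contravariant form, the polarization, for which the canonical basis of $\Delta_\la$ is almost orthonormal and $\nabla_\la$ is the dual lattice. Tensor products of polarizations are polarizations. In a tensor product of $V_\la$'s the unit ball is the crystal lattice. A morphism of operator norm at most one reduces modulo $q$ to a map commuting with the Kashiwara operators.

\item[(F2)] \cite[Ch.~27, 29]{Lus}, \cite{Kan}, \cite[\S4.1]{Rou}. Tensor products preserve $\Delta$-filtered and $\nabla$-filtered modules, and $\operatorname{Ext}^1(\Delta_\la,\nabla_\mu)=0$. For each $\la$ there is $T_\la\in\cT$ with weights $\le\la$ and with $\la$-weight space of rank one. It comes with maps $\Delta_\la\to T_\la\to\nabla_\la$ composing to the inclusion. Every $\nabla$-filtered module $M$ is a quotient, with $\nabla$-filtered kernel, of a finite sum of modules $T_\mu$ with $\mu$ a weight of $M$.

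\item[(F3)] \cite[\S\S4.2, 24.1, 27.3]{Lus}. The bar involution of $U_q(\g)$ and the quasi-$R$-matrix define an antilinear monoidal involution of the category of modules, over $\cA$ or $\Q(q)$. It fixes $V_\la,\Delta_\la,\nabla_\la$, with their highest weight vectors. It is pivotal, because $\bar d_\la=d_\la$.

\item[(F4)] \cite[\S\S27.2, 27.3]{Lus}. The $\cA$-module $\Hom(\Delta_{\la_1}\ot\cdots\ot\Delta_{\la_n},\cA)$ has a bar invariant basis which is almost orthonormal for the dual of the polarization. Indeed, the canonical basis of the tensor product is bar invariant and almost orthonormal, and a subset of its dual basis spans the invariant functionals.
\end{enumerate}

By (F1), $\Delta_\la\ot\LL=\nabla_\la\ot\LL$. Splitting off highest weights, we see that over $\LL$ every $\Delta$-filtered module is a direct sum of Weyl modules. In particular, all ordinary clasps are defined over $\LL$.

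Write $f^\dagger$ for the adjoint of a morphism $f$. We scale the polarization of $V_\la^*$ so that coevaluation has square norm $d_\la$. Then cups are adjoint to caps, and $\dagger$ acts on diagrams by reflection. It preserves morphisms defined over $\LL$.

\subsection{Definition of the Skein Module}

\begin{defn}\label{def-skein}
Let $\Sigma$ be a compact oriented surface with finitely many marked points on its boundary. Each is incoming or outgoing and is labelled by a dominant weight. A \textbf{web} is an embedded graph ending at the marked points, with edges labelled by objects and vertices by morphisms of a pivotal category. The skein module is spanned by webs, modulo isotopy and all relations which hold in the category inside a disc.

We write $\Sk(\Sigma)$ for the skein module of $\cT$, with $T_\la$ at a point labelled $\la$. We write $H(\Sigma)$ for the skein module of the category of modules over $\FF$, with $V_\la$ at such a point.
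\end{defn}

There is a map $\pi:\Sk(\Sigma)\to H(\Sigma)$, which composes with $\Delta_\la\to T_\la$ at incoming points and with $T_\la\to\nabla_\la$ at outgoing points. Call its image $H_\cA(\Sigma)$. By (F3), bar acts on the $\Q(q)$-form of $H(\Sigma)$. It preserves $H_\cA(\Sigma)$, since by (F2) any map from a tilting module to $\nabla_\la$ lifts to $T_\la$, and dually. Without marked points it also acts on $\Sk(\Sigma)$.

We use the two standard cutting rules \cite{Wal,Kir,Coo}. If $\Sigma'$ is obtained by cutting along a properly embedded arc, then
\begin{equation}\label{arc}
H(\Sigma)=\bigoplus_{\ka\in P^+}H(\Sigma';\ka,\ka),
\end{equation}
where one new marked point is incoming and the other is outgoing. If instead we cut along a circle, then $H(\Sigma)$ is the quotient of this direct sum by the relation which moves an annular web from one side of the cut to the other.

Suppose that $\partial\Sigma\neq\emptyset$. A \textbf{filling system} is a set of disjoint arcs cutting $\Sigma$ into discs. For a disc, $H$ is a morphism space, and we put $(f,g)=\tr(f^\dagger g)$. This is invariant under rotation; for three marked points it is a trihedron pairing. In general, choose a filling system and declare \eqref{arc} to be orthogonal, with the form on the summand $\ka$ divided by $d_\ka$.

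This form is independent of the filling system. Any two systems are related by adding and deleting arcs \cite{Hat}. Adding an arc changes nothing, because Schur's lemma gives
\[
\tr\big((gf)^\dagger g'f'\big)=\tr(g^\dagger g')\tr(f^\dagger f')/d_\ka
\]
when $f,f'$ have target $V_\ka$. We normalize the form by
\[
\ip xy=(x,y)\prod_{\la\text{ outgoing}}\delta_\la .
\]
For this normalization, the factor attached to an arc is $(\delta_\ka d_\ka)^{-1}\in1+q\Z[[q]]$.

\subsection{Surfaces with Boundary}

Call a web in $\Sk(\Sigma)$ \textbf{degenerate} if, at some marked point labelled $\la$, its strand factors through $T_\nu$ with $\nu<\la$.

\begin{lemma}\label{disc}
If $\Sigma$ is a disc, then $H_\cA(\Sigma)$ has a bar invariant almost orthonormal basis, which is also an $\FF$-basis of $H(\Sigma)$. The kernel of $\pi$ is spanned by degenerate webs.
\end{lemma}

\begin{proof}
Taking invariants is exact on $\nabla$-filtered modules. The maps $T_\la\to\nabla_\la$ and $T_\la^*\to\Delta_\la^*$ have $\nabla$-filtered kernels with lower weights, and these kernels are covered by tilting modules as in (F2). Apply this to one tensor factor at a time. We obtain the claim about $\ker\pi$, and we find that $H_\cA(\Sigma)$ is the full module of invariants in a tensor product of $\nabla_\la$'s and $\Delta_\la^*$'s.

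If all points are incoming, the basis is given by (F4). For the pair $(\la,\la^*)$, (F4) gives a bar invariant isomorphism $V_\la^*\cong V_{\la^*}$ which takes $\nabla_\la^*$ to $\Delta_{\la^*}$. The corresponding pairing has square norm in $1+q\Z[[q]]$, whereas evaluation has square norm $d_\la$. So exchanging an incoming $\la^*$ for an outgoing $\la$ multiplies $\ip{\ }{\ }$ by an element of $1+q\Z[[q]]$. The general case follows.
\end{proof}

Given a filling system, a \textbf{spin network} consists of a dominant weight on each arc and a basis element from Lemma \ref{disc} in each disc. Its level is its tuple of weights, ordered componentwise. Spin networks form a bar invariant almost orthonormal basis of $H(\Sigma)$. Their $\LL$-span is the span of all webs defined over $\LL$. Hence the reduction and the crystal of $H(\Sigma)$ do not depend on the filling system.

\begin{prop}\label{bordered}
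Let $\Sigma$ be connected with non-empty boundary. Each crystal element $z$ has a unique bar invariant lift $G(z)\in H_\cA(\Sigma)$. Taken up to sign, these \textbf{canonical elements} form an almost orthonormal $\cA$-basis. For every filling system and spin network $s$, the difference $G(s)-s$ is a combination of spin networks of lower level. The kernel of $\pi$ is spanned by degenerate webs.
\end{prop}

\begin{proof}
Lift the vertices of each spin network $s$ along $\pi$, and join them with strands $T_\ka$ to get $w_s\in\Sk(\Sigma)$. By (F2), every tilting module is a summand of a sum of $T_\ka$'s. So $\Sk(\Sigma)$ is spanned by webs meeting each arc in one strand $T_\ka$. If the part in one disc is degenerate at an arc, sliding a morphism across that arc lowers the level. By Lemma \ref{disc} and induction, the $w_s$ and the degenerate webs span $\Sk(\Sigma)$.

Over $\LL$, and also over $\Q(q)$, the module $T_\ka$ is the sum of $\Delta_\ka$ and Weyl modules of lower weight. So over either ring, $\pi(w_s)$ is $s$ plus terms of lower level. Now apply Lemma \ref{triangular} to the $\pi(w_s)$.
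\end{proof}

Without marked points there are no degenerate webs. This proves Theorem \ref{main} when $\partial\Sigma\ne\emptyset$.

\section{Triple Clasp Formula in the Annulus}\label{sec-ann}

\subsection{The Annular Category}

Consider an annulus with an incoming point $\la$ on one circle and an outgoing point $\mu$ on the other. By \eqref{arc}, its skein space is
\[
\bigoplus_{\ka\in P^+}\Hom(V_\la\ot V_\ka,\,V_\ka\ot V_\mu).
\]
We call $\ka$ the \textbf{loop}, and write $A(\la,\mu)$ for the completion. Any $f:V_\la\ot Z\to Z\ot V_\mu$ gives an element: decompose $Z$ into simple modules and add the diagonal blocks. If $g:V_\mu\ot Z'\to Z'\ot V_{\mu'}$, then gluing annuli gives the composite
\begin{equation}\label{comp}
gf=(1_Z\ot g)(f\ot1_{Z'}).
\end{equation}
This is the tube category; see \cite{GJ}. Let $f^*$ be obtained from $f^\dagger$ by bending both $Z$ strands. Then $(gf)^*=f^*g^*$. Also, $(f,g)$ is the trace of the loop zero part of $f^*g$, and of $gf^*$. Consequently
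\begin{equation}\label{adj}
(gf,h)=(f,g^*h)=(g,hf^*).
\end{equation}

A morphism with loop $\ka$ has \textbf{slope} $\nu$ if it factors through copies of $V_{\ka+\nu}$. Slopes are weights of both $V_\la$ and $V_\mu$. The weights $\ka$ and $\ka+\nu$ are the labels of a filling system with two arcs.

Let $\|f\|$ be the largest operator norm of a component of $f$. By \eqref{comp}, $\|gf\|\le\|g\|\|f\|$. Since $|d_{\ka+\nu}/d_\ka|=|\delta_\nu|^{-1}$, where $\delta_\nu=q^{(2\rho,\nu)}$,
\begin{equation}\label{norms}
|f|=|q|^{(\rho,\mu-\nu)}\,\|f\|\qquad\text{if $f\in A(\la,\mu)$ has slope $\nu$.}
\end{equation}
Both norms are maxima over slopes. It follows that
\begin{equation}\label{bounded}
|gf|\le C\,|g|\,|f|\qquad\text{for } f\in A(\la',\la),\ g\in A(\la,\mu),
\end{equation}
with $C$ depending only on $\la,\la'$. So composition extends to the completions.

Let $\tau$ be the Dehn twist of the annulus, given by composing with the identity map of $V_\la\ot V_\la$. It is an isometry, and $\tau(gf)=(\tau g)f=g(\tau f)$.

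\subsection{Elementary Diagrams}

Let $B_\ka$ be the crystal of $V_\ka$, and write $u$ for any highest weight generator. For a crystal element $b$ put $\ep(b)=\sum_i\ep_i(b)\varpi_i$. The operator $\tilde f_i$ acts on the first factor of $b\ot b'$ if $\varphi_i(b)>\ep_i(b')$, and otherwise on the second. The highest weight elements of $B_\ka\ot B_\mu$ are the $u\ot b$ with $\ka-\ep(b)\in P^+$.

We regard the crystals of loops as subsets of $B_\infty$, and for their elements $\wt$ denotes the weight in $B_\infty$. The inclusion $B_\ka\subset B_\infty$ preserves $\ep$. For $y\in B_\ka$, the element $\tilde f_iy$ lies in $B_\ka$ exactly when $\ep_i(y)+(\alpha_i^\vee,\ka+\wt y)>0$.

Every crystal embedding $B_\eta\to B_\ka\ot B_\mu$ lifts to a morphism of norm one over $\LL$. Indeed, after rescaling by a power of $q$, the basis in Lemma \ref{disc} sends the highest weight vector of $V_\eta$ to an almost orthonormal family. Up to sign, these vectors reduce to distinct highest weight elements, and a dimension count shows that all occur. We fix such lifts.

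\begin{defn}
Let $i:B_{\ka+\nu}\to B_\la\ot B_\ka$ and $o:B_{\ka+\nu}\to B_\ka\ot B_\mu$ be embeddings, with $i(u)=u\ot x$ and $o(u)=u\ot b$. Thus $b\in B_\mu$ has weight $\nu$. The associated \textbf{elementary diagram} is
\[
[x,\ka,b]=q^{-(\rho,\mu-\nu)}\,o\circ i^\dagger\in A(\la,\mu).
\]
It is \textbf{stable} if $x\in B_{\ka-\ep(b)}$.
\end{defn}

The elementary diagrams form an almost orthonormal basis over $\LL$, so up to sign they represent the crystal of $A(\la,\mu)$.

\begin{lemma}\label{crystal}
With $o$ and $b$ as above, let $y\in B_{\ka+\nu}$ and $o(y)=y'\ot b'$. Then $\wt b'\le\nu$. Equality holds if and only if $y\in B_{\ka-\ep(b)}$, and then $o(y)=y\ot b$.
\end{lemma}

\begin{proof}
Reach $y$ from $u$ by operators $\tilde f_i$, and apply the same operators to $u\ot b$. Equality holds exactly when all of them act on the first factor. This means that at each step, $\varphi_i$ computed in $B_\ka$ exceeds $\ep_i(b)$. Equivalently, $\varphi_i$ computed in $B_{\ka-\ep(b)}$ is positive at each step.
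\end{proof}

Note that $B_{\ka-\ep(b)}\subset B_{\ka+\nu}$, since $\nu+\ep(b)$ is dominant.

\begin{lemma}\label{twist}
Let $z=[x,\ka,b]$ have slope $\nu$. If $z$ is stable, then $\tau z\equiv[x,\ka+\nu,b]$. Otherwise $\tau z\equiv\pm z'$ for an elementary diagram $z'$ whose slope $\nu'$ satisfies $(\rho,\nu')>(\rho,\nu)$.
\end{lemma}

\begin{proof}
Since $\tau$ permutes the crystal, $\tau z\equiv\pm z'$ for some elementary $z'$, of slope $\nu'$ say. We have $\|z'\|\le\|\tau z\|\le\|z\|$, so $(\rho,\nu')\ge(\rho,\nu)$ by \eqref{norms}. If equality holds, then $z'$ contributes to the crystal map induced by $\tau(o\,i^\dagger)$.

Sliding $i^\dagger$ around the annulus gives $\tau(o\,i^\dagger)=(i^\dagger\ot1)(1\ot o)$, with loop $\ka+\nu$. On crystals, $1\ot o$ sends a highest weight element $u\ot y$ to $u\ot y'\ot b'$. The map $i^\dagger\ot 1$ kills this unless $y'=x$, in which case the result is $u\ot b'$. By Lemma \ref{crystal}, all slopes which occur are $\le\nu$. The slope $\nu$ occurs exactly when $z$ is stable, and then its only term has $y=x$ and $b'=b$.
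\end{proof}

There are finitely many slopes. Hence for any crystal element $z$ and all large $j$, the element $\tau^jz$ is stable with a fixed slope $\nu$. Each further twist adds $\nu$ to the loop, so $\nu$ is dominant.

\begin{defn}
This dominant weight $\nu\le\la,\mu$ is the \textbf{neck} of $z$.
\end{defn}

A stable diagram of dominant slope $\nu$ has neck $\nu$. For $\nu\in P^+$, put $J_\nu=\{j:(\alpha_j^\vee,\nu)=0\}$. Let $K_\nu$ be the character ring of the Levi subgroup of $G$ with simple roots $J_\nu$. We make its irreducible characters $\chi_\beta$ orthonormal.

\begin{lemma}\label{product}
Let $g=[u,\ka,b]\in A(\nu,\mu)$ and $h=[x,\beta,u]\in A(\la,\nu)$, both of slope $\nu$.
\begin{enumerate}
\item Suppose $\ka=\ep(b)$. Then $gh$ is supported in levels $\le(\beta+\ka,\beta+\ka+\nu)$, and its component at that level is $\equiv[x,\beta+\ka,b]$.
\item Suppose $\la=\nu$, so $x=u$. If $\chi_{\ka-\ep(b)}\chi_\beta=\sum_\eta m_\eta\chi_\eta$ in $K_\nu$, then $gh\equiv\sum_\eta m_\eta[u,\eta+\ep(b),b]$.
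\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{comp}, $q^{(\rho,\mu-\nu)}gh$ is represented by a map
\[
V_\la\ot V_\beta\ot V_\ka\longrightarrow V_\beta\ot V_\nu\ot V_\ka\longrightarrow V_\beta\ot V_\ka\ot V_\mu
\]
of norm at most one. This gives the bound on levels. We compute the slope $\nu$ part on crystals, working backwards from a highest weight element $u\ot y\ot b'$ with $\wt b'=\nu$.

By Lemma \ref{crystal}, this element is in the image of the second arrow exactly when $b'=b$ and $y\in B_{\ka-\ep(b)}$. Its preimage is $u\ot c\ot y'$, where $c\ot y'$ is the image of $y$ under $B_{\nu+\ka}\to B_\nu\ot B_\ka$. As $u\ot c$ is of highest weight, this is in the image of the first arrow exactly when $c=u$. By the tensor product rule, $c=u$ exactly when $y$ is reached from $u$ using only the $\tilde f_j$ with $j\in J_\nu$. Then $y'=y$, and the preimage under the first arrow is $u\ot x\ot y$. This term belongs to a diagonal block when $x\ot y$ and $u\ot y$ lie in the same component of $B_\beta\ot B_\ka$.

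In case (1) we must have $y=u$, and $x\ot u$ is the element $x$ of the component $B_{\beta+\ka}$. In case (2) all terms are diagonal. They are indexed by the $y$ in the Levi crystal of highest weight $\ka-\ep(b)$ with $\beta-\ep(y)\in P^+$, which is the tensor product rule for the Levi subgroup. All other slopes are $<\nu$ in this case, so by \eqref{norms} they contribute terms of norm less than one.
\end{proof}

\subsection{Formulas}

Let $\Sigma$ be connected with at least two boundary circles. A \textbf{hole} is a boundary circle with exactly one marked point. Fix an incoming hole, and write $H(\la)$ for the completion of $H(\Sigma)$ when its label is $\la$.

Choose an arc which starts on another boundary circle, goes around the hole, and returns. It cuts off an annulus, leaving a surface $\Sigma_0$. By \eqref{arc}, $H(\la)$ is the completion of an orthogonal sum
\begin{equation}\label{hole}
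\bigoplus_{\mu\in P^+}H(\Sigma_0;\mu)\ot A(\la,\mu).
\end{equation}
Gluing an annulus to the hole gives an action $H(\la)\times A(\la',\la)\to H(\la')$, on the second tensor factor. It satisfies \eqref{bounded}, and $f^*$ acts as the adjoint of $f$. The twist $\tau$ acts by a diffeomorphism, so it permutes the canonical elements.

Define the neck of a crystal element of $H(\la)$, or of its canonical lift, using the second factor of \eqref{hole}. Call the element \textbf{taut} if its neck is $\la$. A \textbf{low web} is a web in $\Sk(\Sigma)$ which meets a circle parallel to the hole in a single strand $T_\nu$ with $\nu<\la$. A $K_\la$-module with a form is \textbf{regular} if it is an orthogonal sum of copies of $K_\la$.

\begin{thm}\label{clasp}
There are self-adjoint idempotents $e_\la\in A(\la,\la)$, defined over $\LL$ and given recursively by
\begin{equation}\label{formula}
e_\la=1-\sum_{\substack{\nu\in P^+\\ \nu<\la}}\ \sum_{\substack{b,b'\in B_\la\\ \wt b=\wt b'=\nu}}L_b\,(N^{-1})_{bb'}\,L_{b'}^*,
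\qquad L_b=[u,\ep(b),b]\,e_\nu\in A(\nu,\la).
\end{equation}
Here, for each $\nu$, the local intersection form $N=(L_b^*L_{b'})$ is an invertible matrix over $R_\nu=e_\nu A(\nu,\nu)e_\nu$. For every surface and hole as above, the following hold.
\begin{enumerate}
\item[(a)] If $\nu<\la$, then $e_\la A(\nu,\la)=0$. In particular, $e_\la$ is central in $A(\la,\la)$.
\item[(b)] If $z$ is taut, then $G(z)e_\la\equiv G(z)$. Otherwise $G(z)e_\la=0$, and $G(z)$ is the image under $\pi$ of an $\cA$-combination of low webs.
\item[(c)] We have $|xr|\le|x||r|$ for $x\in H(\la)e_\la$ and $r\in R_\la$. The reduction of $R_\la$ is isometrically isomorphic to the ring $K_\la$, and the reduction of $H(\la)e_\la$ is a regular module.
\item[(d)] Let $z$ be taut, let $\chi\in K_\la$ be irreducible, and write $z\chi=\sum m_{z'}z'$ in the reduction. The composite of any lifts along $\pi$ of $G(z)$ and $G(\chi)$ maps to $\sum m_{z'}G(z')$, modulo images of low webs.
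\end{enumerate}
\end{thm}

By (b), tautness does not depend on the arc in \eqref{hole}. Also, the $G(z)e_\la$ with $z$ taut form, up to sign, an almost orthonormal topological basis of $H(\la)e_\la$. This is the basis used to define the reductions in (c).

If $\nu\not\le\nu'$, then $A(\nu,\nu')$ has no taut elements. Together with (a), this gives
\begin{equation}\label{schur}
e_{\nu'}A(\nu,\nu')e_\nu=0\qquad\text{for }\nu\ne\nu'.
\end{equation}

\begin{rmk}\label{rotate}
An outgoing hole labelled $\la$ is an incoming hole labelled $\la^*$. Rotating diagrams through a half turn identifies $A(\la,\mu)$ with $A(\mu^*,\la^*)$. This commutes with $\tau$ and sends slope $\nu$ to slope $\nu^*$. It takes $e_\la$ to $e_{\la^*}$, because $1-e_\la$ is the unit of the ideal of morphisms factoring through lower weights. So the theorem also applies to outgoing holes, with annuli acting on the left.
\end{rmk}

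\subsection{Proof of the Annular Clasp Formula}

We argue by induction on $(\rho,\la)$. We may use the theorem, \eqref{schur} and Remark \ref{rotate} for all dominant $\nu<\la$.

\medskip\noindent\textbf{Step 1: the idempotent.}
Let $\nu<\la$ and $\mu\in P^+$. Define $L_b\in A(\nu,\mu)$ as in \eqref{formula}, for $b\in B_\mu$ of weight $\nu$. Step 4 below, applied to $\nu$, shows that the reduction of $A(\nu,\mu)e_\nu$ has orthonormal basis $(L_b\chi)$. Hence the $L_b$ generate $A(\nu,\mu)e_\nu$ over $R_\nu$. By \eqref{adj},
\[
\ip{\delta_\mu\delta_\nu^{-1}L_b^*L_{b'}}{r}=\ip{L_{b'}}{L_br}\qquad(r\in R_\nu).
\]
Letting $r$ run through lifts of the irreducible characters, we obtain
\begin{equation}\label{gram}
\delta_\mu\delta_\nu^{-1}L_b^*L_{b'}\equiv\begin{cases}e_\nu&b=b',\\0&b\ne b'.\end{cases}
\end{equation}
So $N$ is invertible by a geometric series, and its inverse is defined over $\LL$.

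Take $\mu=\la$, and let $p_\nu$ be the inner sum in \eqref{formula}. It is a self-adjoint idempotent which acts as the identity on $A(\nu,\la)e_\nu$. By \eqref{schur}, it kills $A(\nu',\la)e_{\nu'}$ for every other $\nu'<\la$. Therefore the $p_\nu$ are orthogonal, and $e_\la$ is a self-adjoint idempotent killing each $A(\nu,\la)e_\nu$. Expanding the identity of $A(\nu,\nu)$ by \eqref{formula} now gives (a).

\medskip\noindent\textbf{Step 2: a basis of $H(\la)p_\nu$.}
By (a) and \eqref{schur}, $H(\la)p_\nu$ is the closed span of $H(\nu)e_\nu A(\la,\nu)$. Let $g$ run through the elements $s\ot[u,\ep(b),b]$ of $H(\nu)$, where $s$ is a spin network on $\Sigma_0$. Let $h$ run through representatives, up to sign, of the crystal elements of neck $\nu$ in $A(\la,\nu)$.

The $ge_\nu$ generate $H(\nu)e_\nu$ topologically over $R_\nu$. By Remark \ref{rotate}, the $e_\nu h$ are an almost orthonormal topological basis of $e_\nu A(\la,\nu)$, and the unit ball of $R_\nu$ acts on this space with norm at most one. It follows from \eqref{gram} that the $ge_\nu h$ are an almost orthonormal topological basis of $H(\la)p_\nu$. It also follows that
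\begin{equation}\label{contract}
|xe_\nu f|\le|x||f|\qquad\text{for }x\in H(\nu),\ f\in A(\la,\nu).
\end{equation}

\medskip\noindent\textbf{Step 3: canonical elements of lower neck.}
For $\nu\le\la$ put $I_{<\nu}=\bigoplus_{\nu'<\nu}H(\la)p_{\nu'}$. This is the closed span of the elements which factor through some $V_{\nu'}$ with $\nu'<\nu$. We prove the following for $\nu<\la$, by a second induction on $\nu$.

\begin{quote}
The crystal of $H(\la)p_\nu$ consists of the elements $z$ of neck $\nu$. For each such $z$, the element $G(z)$ lies in $H(\la)p_\nu\oplus I_{<\nu}$ and is the image of a combination of low webs.
\end{quote}

The inductive hypothesis implies that $I_{<\nu}$ is the closed span of the canonical elements of neck $<\nu$.

Take $g$ and $h$ as in Step 2. After applying a power of $\tau$, and using \eqref{contract} to change the representative, we may assume $h=[x,\beta,u]$. Put $z=s\ot[x,\beta+\ep(b),b]$. This is stable of slope $\nu$, and every stable element of slope $\nu$ has this form. By Lemma \ref{product}(1) and the triangularity in Proposition \ref{bordered}, the coefficient of $G(z)$ in $gh$ is $\equiv1$. Since $gh-ge_\nu h\in I_{<\nu}$, the same is true for $ge_\nu h$. But $ge_\nu h$ represents a crystal element, so $ge_\nu h\equiv z$. This proves the first assertion.

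Now lift $G(g)$ and $G(h)$ along $\pi$ and compose them along $T_\nu$. The result is a combination of low webs; call its image $w\in H_\cA(\Sigma)$. The difference $w-G(g)G(h)$ factors through weights lower than $\nu$, and so does its bar conjugate. Hence
\begin{equation}\label{two}
w-\bar w\in I_{<\nu}\qquad\text{and}\qquad w-G(g)e_\nu G(h)\in I_{<\nu}.
\end{equation}
Expand $w$ in the canonical basis, and consider the coefficients of those elements whose neck is not $<\nu$. They are Laurent polynomials, and the first relation shows that they are bar invariant. By the second relation they are the coefficients of $G(g)e_\nu G(h)$, which is $\equiv z$ by \eqref{contract}. So they lie in $\Z[q]$ and are therefore constants. Thus $w$ is $G(z)$ plus an $\cA$-combination of canonical elements of neck $<\nu$. This completes the second induction.

We conclude that $H(\la)(1-e_\la)$ is the closed span of the canonical elements which are not taut. A taut canonical element pairs with all of these into $q\Z[[q]]$, so its orthogonal projection to this space has norm less than one. This proves (b).

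\medskip\noindent\textbf{Step 4: the module structure.}
The elementary diagrams of slope $\la$ in $A(\la,\mu)$ are the $[u,\eta+\ep(b),b]$, with $\eta\in P^+$ and $\wt b=\la$. By Lemma \ref{twist}, $\tau$ adds $\la$ to $\eta$, and up to sign every taut element takes this form after enough twists. A weight $\eta$ is dominant for $J_\la$ exactly when $\eta+j\la\in P^+$ for large $j$. So the taut elements, up to sign, are indexed by pairs $(b,\chi_\eta)$ with $\chi_\eta$ any irreducible character in $K_\la$. The twist $\tau$ multiplies $\chi_\eta$ by the invertible character $\chi_\la$.

Since $e_\la$ is central, Lemma \ref{product}(2) gives
\[
(b,\chi_\eta)\cdot(u,\chi_\beta)\equiv(b,\chi_\eta\chi_\beta)
\]
for $\eta,\beta\in P^+$. Twisting gives the same formula for all $\eta,\beta$. Multiplied by $e_\la$, the representatives used here form almost orthonormal topological bases. This proves (c) for the annulus, with the generators $L_b$ claimed in Step 1. The general case follows from \eqref{hole}.

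Finally, the relations \eqref{two} hold for the composite in (d), with $\nu=\la$. By (c), $G(z)e_\la G(\chi)$ has norm at most one and reduces to $z\chi$. The argument following \eqref{two} shows that the taut coefficients are the integers $m_{z'}$, and (b) accounts for the others. This proves (d) and the theorem. \qed

\section{Closed Surfaces}\label{sec-closed}

\subsection{A Convergence Estimate}

The next lemma is where negative Euler characteristic is used.

\begin{lemma}\label{decay}
Let $\Sigma$ be connected, with negative Euler characteristic and $n\ge2$ boundary circles, all of them holes. Fix elements $x$ and $y$ of the completed skein spaces for two labellings of the holes. Let $a=(a_1,\dots,a_n)$ range over tuples of annular morphisms taking the first labelling to the second, where $a_k$ has loop $\ka_k$ and $|a_k|\le1$. Then $(xa,y)\to0$, uniformly in $a$, as $(\ka_1,\dots,\ka_n)$ leaves every finite set.
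\end{lemma}

\begin{proof}
By Remark \ref{rotate} we may take all holes to be incoming, so that all loops are oriented in the same way relative to $\partial\Sigma$. By \eqref{bounded} we may take $x$ and $y$ to be spin networks for one filling system. If it has $E$ arcs and $D$ discs, then $D-E$ is the Euler characteristic. Constants $C$ below depend only on $x$ and $y$.

The web $xa$ meets an arc in $V_\ka\ot X\ot V_{\ka'}^*$, where $X$ is the label of $x$, and $\ka,\ka'$ are the loops at the two ends of the arc. Let $Y$ be the label of $y$ on this arc. Choose a basis $\{\phi\}$ of $\Hom(Y\ot V_{\ka'},V_\ka\ot X)$, and let $\{\phi^\vee\}$ be the basis of maps in the opposite direction which is dual for the trace pairing.

For each disc, join the part of $xa$ in that disc to the mirror image of the part of $y$. At each arc, make the join with $\phi$ on one side and with $\phi^\vee$ on the other. Decomposing $V_\ka\ot X\ot V_{\ka'}^*$ into simple modules in the definition of the form, we see that $(xa,y)$ is the sum, over all choices of the $\phi$, of the product of these $D$ closed webs.

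The morphism space above vanishes unless $\ka-\ka'$ lies in a fixed finite set. As $\Sigma$ is connected, we may assume that all differences $\ka_k-\ka_1$ are bounded. Put $d=|d_{\ka_1}|$, which tends to infinity. Choose each $\phi$ to be a projection followed by an inclusion, as for elementary diagrams. Then $\|\phi\|\le1$ and $\|\phi^\vee\|\le C/d$.

In each closed web, the strands labelled by the $\ka_k$ form one coherently oriented circle, with the part of $x$ on one side and the part of $y$ on the other. So the web is the trace of an endomorphism of some $V_{\ka_k}$. This endomorphism is built by composition and tensor product from identity maps, from the $\phi$, $\phi^\vee$ and $a_k$ along the circle, and from fixed morphisms. No strand labelled by a $\ka_k$ needs to be bent to write it down. The absolute value of the web is therefore at most $Cd$ times the product of the operator norms of these $\phi$, $\phi^\vee$ and $a_k$. The $\|a_k\|$ are bounded by \eqref{norms}. Multiplying over the discs gives $|(xa,y)|\le Cd^{D-E}$.
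\end{proof}

\subsection{Definition of the Form}

From now on $\Sigma$ is closed, of genus at least two. Let $\gamma$ consist of one or two disjoint oriented curves with connected complement, and let $\Sigma_\gamma$ be the surface cut along $\gamma$. Put one incoming and one outgoing point on the two copies of each curve.

When $\gamma$ has two components, a label $\la$ means a pair of dominant weights, ordered componentwise. The symbols $A(\la,\mu)$, $e_\la$ and $K_\la$ then mean the corresponding tensor products, completed in the first case.

Let $M(\la,\mu)$ be the completion of $H(\Sigma_\gamma)$ with incoming label $\la$ and outgoing label $\mu$. Annuli act on both sides. For $x\in M(\la,\la)$ and $y\in M(\mu,\mu)$, define
\begin{equation}\label{closedform}
\ip xy_\gamma=\sum_a\ip{ax}{ya^\vee}.
\end{equation}
Here $a$ runs over the elementary diagrams in $A(\la,\mu)$, and $(a^\vee)$ is the dual basis for $\ip{\ }{\ }$. The normalizing factors $\delta_\mu$ cancel, so we may equally use $(\ ,\ )$ throughout.

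We have $(ax,ya')=(ax(a')^*,y)$, which tends to zero as $(a,a')\to\infty$ by Lemma \ref{decay}. So the sum converges. By \eqref{bounded} and the ultrametric inequality, it is continuous in $x$ and $y$. It is symmetric, and it takes values in $\LL$ on elements defined over $\LL$.

\begin{lemma}\label{cyclic}
If $x\in M(\la,\la')$ and $f\in A(\la',\la)$, then $\ip{fx}{y}_\gamma=\ip{xf}{y}_\gamma$ for all $y$. Hence \eqref{closedform} defines a form on $H(\Sigma)$.
\end{lemma}

\begin{proof}
By \eqref{adj}, $(af,(a')^\vee)=(a,(a')^\vee f^*)$. Expand $af$ in the sum for the left side, and expand $(a')^\vee f^*$ in the sum for the right side. Both become
\[
\sum_{a,a'}\big(af,(a')^\vee\big)\,(a'x,ya^\vee),
\]
where $a\in A(\la,\mu)$ and $a'\in A(\la',\mu)$ are elementary. The first factor is bounded and the second tends to zero, so the order of summation does not matter.
\end{proof}

\begin{prop}\label{independent}
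The form on $H(\Sigma)$ does not depend on $\gamma$. In particular, it is invariant under the mapping class group.
\end{prop}

\begin{proof}
Let $\gamma=\gamma_1\cup\gamma_2$. We claim that $\ip{\ }{\ }_\gamma=\ip{\ }{\ }_{\gamma_1}$. In \eqref{closedform} we may sum first over the annular diagrams at $\gamma_2$. It suffices to show that this inner sum computes the form of Section \ref{sec-webs} on $\Sigma_{\gamma_1}$.

In $\Sigma_\gamma$, choose disjoint arcs which start and end on a copy of $\gamma_1$ and enclose the two copies of $\gamma_2$. In $\Sigma_{\gamma_1}$ the same arcs cut off an annulus with core $\gamma_2$. The remaining piece is the same in both surfaces. So the claim reduces to the identity
\[
\sum_a(af,f')\,(g,g'a^\vee)=(gf,g'f')
\]
for annular morphisms, where $gf$ factors through $V_{\la_2}$ and $g'f'$ through $V_{\mu_2}$. By \eqref{adj}, the left side is
\[
\sum_a(a,f'f^*)\big((g')^*g,a^\vee\big)=\big((g')^*g,f'f^*\big)=(gf,g'f').
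\]

Now consider the graph whose vertices are non-separating curves and whose edges are disjoint pairs with connected complement. In genus at least two it is connected \cite[Theorem 1.1]{Har}. The proposition follows.
\end{proof}

\begin{example}\label{ex-empty}
For empty webs, the computation in Lemma \ref{decay} gives a factor $d_\ka$ for each disc and $d_\ka^{-1}$ for each arc. So in genus $g$,
\[
\ip\emptyset\emptyset=\sum_{\ka\in P^+}d_\ka^{\,2-2g}\in1+q\Z[[q]].
\]
\end{example}

\subsection{Proof of the Main Theorem}

Fix $\gamma=\gamma_1\cup\gamma_2$, so that $\Sigma_\gamma$ has four holes. Put $M_\la=e_\la M(\la,\la)e_\la$. By Theorem \ref{clasp}(b), it has an almost orthonormal topological basis consisting, up to sign, of the $e_\la G(z)e_\la$ with $z$ taut at all four holes. Its reduction is a bimodule over $K_\la$.

\begin{lemma}\label{free}
There is a set $X_\la$ of crystal elements of $M_\la$ such that the products $\chi z\chi'$, for $z\in X_\la$ and irreducible $\chi,\chi'\in K_\la$, form an orthonormal basis of the reduction.
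\end{lemma}

\begin{proof}
Call a crystal element \emph{reduced} at a hole if it generates its summand of the regular module in Theorem \ref{clasp}(c). At each hole, every taut element is a reduced element times an irreducible character. This character is determined up to multiplication by invertible characters.

Any two of the four holes can be enclosed by disjoint arcs based on a third boundary circle. In the resulting decomposition, the two actions take place on different tensor factors. So acting at one hole changes neither tautness nor the class of the character at another.

Treating the holes in turn, we find that every crystal element of $M_\la$ is a product of four irreducible characters with an element reduced at all four holes. Conversely, every such product is a crystal element. Two such expressions for one element differ by invertible characters.

It remains to show that the group of quadruples of invertible characters acts freely on crystal elements modulo sign. We can then take $X_\la$ to be a set of orbit representatives among the reduced elements.

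Suppose that $z\xi=\pm z$ with $\xi\ne1$. The group is torsion free, so the powers $\xi^m$ are distinct. Choose quadruples $a^{(m)}$ of elementary diagrams representing $\pm\xi^m$, and put $x=e_\la G(z)e_\la$. By Theorem \ref{clasp}(a) and (c), $\ip{xa^{(m)}}{x}\equiv\pm1$ for every $m$. But only finitely many elementary diagrams have a given loop, so this contradicts Lemma \ref{decay}.
\end{proof}

Consider triples $t=(\la,\chi,z)$, with $z\in X_\la$ and $\chi\in K_\la$ irreducible. We call $\la$ the level of $t$, and we put
\[
s_t=e_\la G(\chi z)e_\la\in M_\la.
\]
Write $x\sim y$ if $x-y$ lies in the radical of $\ip{\ }{\ }_\gamma$ on $\bigoplus_\la M(\la,\la)$.

\begin{lemma}\label{standard}
The $s_t$ are almost orthonormal for $\ip{\ }{\ }_\gamma$. If $x\in M(\la,\la)$ is defined over $\LL$, then $x$ is equivalent under $\sim$ to a convergent $\LL$-combination of the $s_t$ of level $\le\la$. For $x-e_\la xe_\la$, only levels $<\la$ are needed.
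\end{lemma}

\begin{proof}
Different levels are orthogonal by \eqref{schur}. Within one level, Theorem \ref{clasp} shows that every term of \eqref{closedform} lies in $\Z[[q]]$, and that modulo $q$ only the taut $a$ contribute. Therefore, by Lemma \ref{free},
\[
\ip{s_{(\la,\chi,z)}}{s_{(\la,\chi',z')}}_\gamma\equiv\sum_{\psi\text{ irreducible}}\ip{\psi\chi z}{\chi'z'\psi}.
\]
Only $\psi=1$ contributes, and its term is $1$ if $(\chi,z)=(\chi',z')$ and $0$ otherwise.

By Lemma \ref{cyclic}, $xe_\la\sim e_\la xe_\la$. In $x(1-e_\la)$, expand $1-e_\la$ by \eqref{formula} and move each $L_{b'}^*$ across the cut. This gives elements of $M(\nu,\nu)$ with $\nu<\la$, defined over $\LL$. By induction it remains to treat $x\in M_\la$.

By Lemma \ref{free}, $M_\la$ has a topological basis of elements $r\,s_{(\la,1,z)}\,r'$, where $r$ and $r'$ lift irreducible characters. Each of these is equivalent to $r'r\,s_{(\la,1,z)}$, which modulo $q$ is an integer combination of the $s_t$ of level $\la$. Apply the same argument to the remainder, and continue. Continuity of the form gives the result.
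\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{bordered} treats surfaces with boundary, so let $\Sigma$ be closed. Give $\Sk(\Sigma)$ the form induced from Proposition \ref{independent}.

Let $F_\la\subset\Sk(\Sigma)$ be the image of $\Sk(\Sigma_\gamma)$, with both labels equal to $\la$, under gluing. Put $F_{<\la}=\sum_{\nu<\la}F_\nu$. By (F2), the $F_\la$ span $\Sk(\Sigma)$. Degenerate webs and low webs glue to elements of $F_{<\la}$. So by Proposition \ref{bordered}, gluing induces a surjection
\[
H_\cA(\Sigma_\gamma)\longrightarrow(F_\la+F_{<\la})/F_{<\la}.
\]
By Theorem \ref{clasp}(b), this map kills each canonical element which fails to be taut at some hole.

Extend $G$ linearly to the reduction of $M_\la$. An annular web can be moved across the cut, so Theorem \ref{clasp}(d) shows that $G(z\chi)$ and $G(\chi z)$ have the same image for every crystal element $z$ of $M_\la$. By Lemma \ref{free}, the quotient is therefore spanned by the images of the $G(\chi z)$ with $z\in X_\la$.

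For $t=(\la,\chi,z)$, let $w_t\in\Sk(\Sigma)$ be obtained by gluing a lift of $G(\chi z)$. By induction, the $w_t$ of level $\le\la$ span $F_\la+F_{<\la}$. We check the two hypotheses of Lemma \ref{triangular}.

Decompose the tilting modules on $\gamma$ over $\LL$. This expresses $w_t$ as the gluing of $G(\chi z)$ plus gluings of elements of lower level. By Lemma \ref{standard}, $w_t$ is equivalent to $s_t$ plus a convergent $\LL$-combination of the $s_u$ of lower level. Such expansions are unique because the $s_t$ are almost orthonormal. So they define a form-preserving linear map on $\Sk(\Sigma)$, and (i) holds.

Decomposing over $\Q(q)$ instead, we see that modulo $F_{<\la}\ot\Q(q)$ the element $w_t$ is the gluing of the bar invariant element $G(\chi z)$. So (ii) holds.

Lemma \ref{triangular} now gives parts (1) and (2). For part (3), take $\gamma_1$ to be the given curve. The submodule in question is the sum of the $F_{(\nu_1,\nu_2)}$ with $\nu_1\le\la$. It is spanned by the $w_t$ of those levels, and hence by the corresponding basis elements.
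\end{proof}

\begin{thebibliography}{99}

\bibitem{BBJ} D. Ben-Zvi, A. Brochier, and D. Jordan. Quantum character varieties and braided module categories. \emph{Selecta Math.} 24, 2018.

\bibitem{BER} E. Bodish, B. Elias, and D. E. V. Rose. Type $B$ webs. arXiv:2607.13252.

\bibitem{BERT} E. Bodish, B. Elias, D. E. V. Rose, and L. Tatham. Type $C$ webs. arXiv:2103.14997.

\bibitem{BW} E. Bodish and H. Wu. Triple clasp formulas for $G_2$. arXiv:2112.01007.

\bibitem{BFK} D. Bullock, C. Frohman, and J. Kania-Bartoszy\'nska. The Yang--Mills measure in the Kauffman bracket skein module. \emph{Comment. Math. Helv.} 78, 2003.

\bibitem{CKM} S. Cautis, J. Kamnitzer, and S. Morrison. Webs and quantum skew Howe duality. \emph{Math. Ann.} 360, 2014.

\bibitem{Coo} J. Cooke. Excision of skein categories and factorisation homology. \emph{Adv. Math.} 414, 2023.

\bibitem{DM} B. Davison and T. Mandel. Strong positivity for quantum theta bases of quantum cluster algebras. \emph{Invent. Math.} 226, 2021.

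\bibitem{El} B. Elias. Light ladders and clasp conjectures. arXiv:1510.06840.

\bibitem{FG} V. Fock and A. Goncharov. Moduli spaces of local systems and higher Teichm\"uller theory. \emph{Publ. Math. IH\'ES} 103, 2006.

\bibitem{GMN} D. Gaiotto, G. Moore, and A. Neitzke. Framed BPS states. \emph{Adv. Theor. Math. Phys.} 17, 2013.

\bibitem{GT} D. Gaiotto and J. Teschner. Schur quantization and complex Chern--Simons theory. Preprint, 2024.

\bibitem{GJ} S. K. Ghosh and C. Jones. Annular representation theory for rigid $C^*$-tensor categories. \emph{J. Funct. Anal.} 270, 2016.

\bibitem{GS1} A. Goncharov and L. Shen. Geometry of canonical bases and mirror symmetry. \emph{Invent. Math.} 202, 2015.

\bibitem{GS2} A. Goncharov and L. Shen. Quantum geometry of moduli spaces of local systems and representation theory. arXiv:1904.10491.

\bibitem{GL} J. Graham and G. Lehrer. The representation theory of affine Temperley--Lieb algebras. \emph{Enseign. Math.} 44, 1998.

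\bibitem{GHKK} M. Gross, P. Hacking, S. Keel, and M. Kontsevich. Canonical bases for cluster algebras. \emph{J. Amer. Math. Soc.} 31, 2018.

\bibitem{Har} J. Harer. Stability of the homology of the mapping class groups of orientable surfaces. \emph{Ann. of Math.} 121, 1985.

\bibitem{Hat} A. Hatcher. On triangulations of surfaces. \emph{Topology Appl.} 40, 1991.

\bibitem{Kan} M. Kaneda. Based modules and good filtrations in algebraic groups. \emph{Hiroshima Math. J.} 28, 1998.

\bibitem{Kas} M. Kashiwara. On crystal bases of the $q$-analogue of universal enveloping algebras. \emph{Duke Math. J.} 63, 1991.

\bibitem{KK} M. Khovanov and G. Kuperberg. Web bases for $\mathrm{sl}(3)$ are not dual canonical. \emph{Pacific J. Math.} 188, 1999.

\bibitem{Kir} A. Kirillov, Jr. String-net model of Turaev--Viro invariants. arXiv:1106.6033.

\bibitem{Kup} G. Kuperberg. Spiders for rank 2 Lie algebras. \emph{Comm. Math. Phys.} 180, 1996.

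\bibitem{Lus} G. Lusztig. \emph{Introduction to quantum groups}. Birkh\"auser, 1993.

\bibitem{Prz} J. Przytycki. Skein modules of 3-manifolds. \emph{Bull. Polish Acad. Sci. Math.} 39, 1991.

\bibitem{QW} H. Queffelec and P. Wedrich. Extremal weight projectors. \emph{Math. Res. Lett.} 25, 2018.

\bibitem{Rou} R. Rouquier. $q$-Schur algebras and complex reflection groups. \emph{Mosc. Math. J.} 8, 2008.

\bibitem{SW} A. Sikora and B. Westbury. Confluence theory for graphs. \emph{Algebr. Geom. Topol.} 7, 2007.

\bibitem{Thu} D. Thurston. Positive basis for surface skein algebras. \emph{Proc. Natl. Acad. Sci. USA} 111, 2014.

\bibitem{Wal} K. Walker. TQFTs. Notes, 2006.

\end{thebibliography}

\end{document}
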